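\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{A proof of Wilde's conjecture on orders of elements and zeros of characters\footnote{2020 Mathematics Subject Classification 20C15, 20C20, 20C33.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\chi$ be an irreducible character of a finite group $G$, and suppose that $\chi(g)\neq0$. By a theorem of Brauer and Nesbitt \cite[Theorem 8.17]{Isaacs}, every prime dividing the order $o(g)$ of $g$ also divides $\abs{G}/\chi(1)$. In 2006, Wilde \cite{Wilde} proposed that the same is true of prime powers:

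\begin{conj}[Wilde]\label{conj}
If $G$ is a finite group, $\chi\in\Irr(G)$ and $\chi(g)\neq0$, then $o(g)$ divides $\abs{G}/\chi(1)$.
\end{conj}

We prove this conjecture for all finite groups, in a stronger form relative to a normal subgroup (Theorem \ref{main}).

We recall what was known. Wilde proved the conjecture for solvable groups. For arbitrary $G$ he showed that $o(g)\prod_{p\mid o(g)}p$ divides $(\abs{G}/\chi(1))^2$ and that $o(g)^3$ divides $\abs{G}^3/\chi(1)^2$ \cite[Theorem 2.1]{Wilde}. Recently Malle, Navarro and Tiep \cite{MNT} reduced the conjecture to a statement on nearly simple groups which can be checked one prime $p$ at a time. They proved that statement for alternating and sporadic groups, for groups of Lie type in characteristic $p$, and in many cases for groups of Lie type in other characteristics. The cases they leave open concern the prime $2$, the primes $3$ and $5$ in exceptional types, and the groups $\mathrm{PSL}_n(\varepsilon q)$ with $p\mid(n,q-\varepsilon)$. As they explain, there are two difficulties. The exponent of a defect group is not bounded by any function of the defect of a character in the block, and little is known about the values of extensions of characters on outer automorphisms.

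Our argument does not compute any such values. We use the Glauberman correspondence to lift a character from the group over $\mathbb{F}_q$ to the group over $\mathbb{F}_{q^f}$, for large primes $f$. Non-vanishing survives this step. The larger group has new prime divisors $\ell$, and by playing its $p$-blocks against its $\ell$-blocks we locate roots of the polynomial in $q$ which gives $\abs{G}/\chi(1)$. The Glauberman correspondence for field automorphisms was studied by Hartley and Turull \cite{HT}, and the principle that blocks at large primes reflect degree polynomials goes back to Brou\'e, Malle and Michel \cite{BMM}. The proof depends on the classification of finite simple groups. It also depends on the cases from \cite{MNT} quoted in Theorem \ref{known}, finitely many of which were checked there by computer.

In Section \ref{Main} we state the theorem and examine a minimal counterexample. In Section \ref{Lie} we deduce the theorem from two results on groups of Lie type, which are proved in Sections \ref{Field} and \ref{Orders}.

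\section{Results for arbitrary $G$}\label{Main}

\begin{thm}\label{main}
Let $N$ be a normal subgroup of a finite group $G$, and let $\chi\in\Irr(G)$ lie over $\theta\in\Irr(N)$. If $g\in G$ and $\chi(g)\neq0$, then
$$o(gN)\quad\text{divides}\quad\frac{\abs{G:N}\,\theta(1)}{\chi(1)}.$$
In particular, Conjecture \ref{conj} is true.
\end{thm}

This relative form was proposed, and proved conditionally, in \cite[Theorem 2.2]{MNT}. Equality holds for a generator of a cyclic group. Taking $N=\ker\chi$, $N=Z(\chi)$ and $N=1$ gives:

\begin{cor}
Suppose that $\chi\in\Irr(G)$ and $\chi(g)\neq0$. Then $o(g\ker\chi)$ divides the codegree $\abs{G:\ker\chi}/\chi(1)$, and $o(gZ(\chi))$ divides $\abs{G:Z(\chi)}/\chi(1)$. If $p^a$ divides $o(g)$, and $\chi$ lies in a $p$-block of defect $d$, then $\chi$ has height at most $d-a$.
\end{cor}

We write $n_p$ for the $p$-part of an integer $n$, and use the block theory in \cite{Navarro} freely. We also use the theorem of Kessar and Malle \cite{KM} that all irreducible characters in a block with abelian defect groups have height zero. By Clifford theory, if $K\trianglelefteq G=K\gen g$ and $\chi(g)\neq0$, then $\chi_K$ is irreducible.

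For the rest of the paper we suppose that Theorem \ref{main} is false, and take a counterexample with $\abs{G:N}$ minimal. The first lemma is the reduction of \cite[Theorem 2.2]{MNT}. We include the argument because we need it in this inductive form.

\begin{lem}\label{reduction}
We may assume that $\chi$ is faithful, $N=Z(G)$, and $G/N=S\gen\alpha\leq\mathrm{Aut}(S)$, where $S$ is a nonabelian simple group and $\alpha=gN$. The order of $\gen\alpha\cap S$ does not divide $\abs S/\chi(1)$.
\end{lem}

\begin{proof}
If $\theta$ is not invariant, the Clifford correspondent of $\chi$ is nonzero on a conjugate of $g$ and gives a smaller counterexample. So a representation affording $\chi$ is the tensor product of a projective extension of $\theta$ and an irreducible projective representation of $G/N$. The latter has nonzero trace at $gN$. Lifting it to a finite central extension of $G/N$, we may assume that $N$ is central.

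Let $N<K\trianglelefteq G$. Some irreducible constituent $\psi$ of $\chi_{K\gen g}$ has $\psi(g)\neq0$, and $\psi_K$ is irreducible. By minimality, $o(gK)$ divides $\abs{G:K}\psi(1)/\chi(1)$. If $K\gen g<G$, then also $o(gN)$ divides $o(gK)\abs{K:N}/\psi(1)$, and we have no counterexample. Thus $G=K\gen g$ for every such $K$. So $\chi_K$ is irreducible, and $c=\abs{\gen{gN}\cap K/N}$ does not divide $\abs{K:N}/\chi(1)$.

Take $K/N$ to be a chief factor. If it is an abelian $p$-group, then $c\leq p$, while $p$ divides $\abs{K:N}/\chi(1)$ because $\chi(1)^2\leq\abs{K:N}$. Hence $K/N=S^n$ with $S$ nonabelian simple. Now $K$ is a central product of $n$ groups, permuted cyclically by $g$, and the module affording $\chi$ is a corresponding tensor product $V_1\otimes\dots\otimes V_n$. Let $\alpha$ be the automorphism of the first factor $S$ induced by $g^n$. Then $\chi(g)$ is the trace of an operator on $V_1$ inducing $\alpha$, and $c$ divides $\abs{\gen\alpha\cap S}$. If $n>1$, minimality applied to a central extension of $S\gen\alpha$ shows that $c$ divides $\abs S/\dim V_1$, a contradiction. So $n=1$. The centralizer of $S$ in $G/N$ is trivial, since proper quotients of $G/N$ are cyclic. Finally $\chi(1)>1$, so $\ker\chi\leq N$, and we may factor out $\ker\chi$.
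\end{proof}

Fix a prime $p$ such that
$$p^k=\abs{\gen\alpha\cap S}_p\quad\text{exceeds}\quad p^d=(\abs S/\chi(1))_p.$$
The following is \cite[Theorem D and Proposition 3.7]{MNT}, in the equivalent formulation given by \cite[Lemma 2.4]{MNT}.

\begin{thm}[Malle, Navarro, Tiep]\label{known}
Let $G/Z(G)=S\gen{gZ(G)}$ be almost simple with socle $S$, and let $\chi\in\Irr(G)$ be faithful with $\chi(g)\neq0$. Then $o(gZ(G))_p$ divides $\abs{G:Z(G)}/\chi(1)$ if $S$ is alternating, sporadic, the Tits group, of type ${}^2B_2$ or ${}^2G_2$, of Lie type with exceptional Schur multiplier, or of Lie type in characteristic $p$.
\end{thm}

The next lemma adapts to a coset the positivity argument in the proof of \cite[Theorem 2.6]{Wilde}.

\begin{lem}\label{small}
We have $k<2d$. In particular, $k\geq3$.
\end{lem}

\begin{proof}
Suppose that $k\geq2d$. Write $S=K/N$ and use bars for images in $G/N$. Let $X$ be the set of elements of the coset $\alpha S$ whose $p$-part is conjugate to $\alpha_p$, and put
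$$m=\frac1{\abs S}\sum_{\bar h\in X}\abs{\chi(h)}^2.$$
The average of $\abs\chi^2$ on $gK$ is $1$ \cite[Lemma 8.14]{Isaacs}, and the same holds for the Galois conjugates of $\chi$. So every conjugate of $m$ lies in $(0,1]$. The indicator function of a $p$-section, multiplied by a suitable power of $p$, is a combination of characters with algebraic integer coefficients \cite[Lemma 2.3]{Wilde}. The average of such a combination over $\alpha S$ is an algebraic integer. Hence $p^am$ is an algebraic integer for some $a$.

Let $\bar h\in X$ with $\chi(h)\neq0$. As $\chi$ is faithful, $C_S(\bar h)=C_K(h)/N$. The $S$-class of $\bar h$ therefore contributes to $m$ the term
$$\frac{\abs{\chi(h)}^2}{\abs{C_S(\bar h)}}=\frac{\abs{\omega_\chi(h)}^2\abs{C_S(\bar h)}}{(\abs S/\chi(1))^2},$$
where $\omega_\chi(h)$ is the value of the central character on the class sum of $h$. Since $C_S(\bar h)$ contains $\gen{\bar h_p}\cap S$, which has order $p^k$, each term is integral at $p$. So $m$ is an algebraic integer, and thus $m=1$.

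It follows that some term is a unit at a given prime over $p$. For this $h$, the number $\omega_\chi(h)$ is a unit there, and $C_S(\bar h)$ has a cyclic Sylow $p$-subgroup. By the min--max theorem, $h$ centralizes a defect group $D$ of the block of $\chi$. Then $D\cap K$ is cyclic modulo a central subgroup, so it is abelian. It is a defect group of the block of $\chi_K$ \cite[Theorem 9.26]{Navarro}, so $\chi_K$ has height zero and $\abs{\overline{D\cap K}}=p^d$. But $g_p$ is conjugate into $D$, so $k\leq d$, a contradiction.
\end{proof}

\section{Groups of Lie type}\label{Lie}

By Theorem \ref{known}, the universal cover of $S$ is $L=\bG^F$, where $\bG$ is simple and simply connected in characteristic $r\neq p$, and $F$ is a Steinberg endomorphism. Either $F$ is a Frobenius endomorphism or $L$ has type ${}^2F_4$. When $r=2$ we use type $C$ in place of type $B$. Let $W$ be the Weyl group and $Z=Z(L)$. Our reference for these groups is \cite{GM}.

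We now change notation. Let $\theta\in\Irr(L)$ be the character obtained from $\chi$, and let $\chi$ denote an extension of $\theta$ to the semidirect product $L\gen\alpha$. By Schur's lemma we still have $\chi(\alpha)\neq0$. We shall reach a contradiction by proving that
\begin{equation}\label{goal}
p^k\abs Z_p\quad\text{divides}\quad\abs L/\theta(1).
\end{equation}

The bijective endomorphisms of $\bG$ generate a group of abstract automorphisms. In it the centralizer of $F$ maps onto $\mathrm{Aut}(L)$, with kernel $\gen F$ \cite[\S\S1.15, 2.5]{GLS}. Let $\Gamma$ be the preimage of $\gen\alpha$; it is abelian. The algebraic automorphisms in $\Gamma$ form a subgroup which embeds in $\gen\alpha$, and the quotient by this subgroup is infinite cyclic. Thus
$$\Gamma=\gen{F_1}\times\gen y,\qquad F\in F_1^m\gen y,$$
where $F_1$ is a Steinberg endomorphism, $y$ is an algebraic automorphism and $m\geq1$.

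Let $x$ generate the Sylow $p$-subgroup of $\gen\alpha\cap S$, and let $\tilde x\in L$ be a $p$-element mapping to $x$. We regard $x$ as an element of the adjoint group $\bG_{\rm ad}$, that is, as an inner automorphism of $\bG$. Then $x\in\gen y$. The group $\bH=C_\bG(\tilde x)$ is connected, reductive and $\Gamma$-stable. So
$$\bT=(Z(\bH)^y)^\circ$$
is a $\Gamma$-stable torus. On its cocharacter lattice $Y(\bT)$, the maps $F_1$ and $F$ act as $q_1w_1$ and $qw$, where $q_1>1$, the map $w_1$ has finite order, $q=q_1^m$ and $w=w_1^m$. Here $q$ is the usual parameter of $L$. Put
$$\mu(X)=\prod_\zeta(1-\zeta X),$$
where $\zeta$ runs over the \emph{distinct} eigenvalues of $w$. Then $\mu(q)$ is the value at $1$ of the minimal polynomial of $F$ on $Y(\bT)$. So it is an integer, and it annihilates the group of $F$-fixed points of $\bT$, and of the image of $\bT$ in $\bG_{\rm ad}$.

We need the following consequence of Lusztig's Jordan decomposition and of the degrees of unipotent characters \cite[Chapters 2 and 4]{GM}. If $\bM$ is $\bG$ or an $F$-stable Levi subgroup, there is a finite set $\cP(\bM)$ of polynomials such that, for every odd $f$ and every $\psi\in\Irr(\bM^{F^f})$,
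$$\vert\bM^{F^f}\vert/\psi(1)=Q(q^f)\quad\text{for some }Q\in\cP(\bM).$$
Each $Q$ has the form $cX^a\prod_i(X-\zeta_i)$, with $c$ an algebraic integer and the $\zeta_i$ roots of unity. If $F$ is a Frobenius endomorphism, then $Q\in\mathbb Z[X]$.

If $F$ is a Frobenius endomorphism and $q\equiv\pm1$ modulo $p$ (modulo $4$ when $p=2$), we denote this sign by $\eta$ and say that \emph{$\eta$ is defined}. In that case, for $j>1$, the cyclotomic values $\Phi_j(\eta q)$ and $\Phi_j(1)$ have the same $p$-part. It is $p$ if $j$ is a power of $p$, and $1$ otherwise. So if $R$ is an integer times a power of $X$ times a product of cyclotomic polynomials, then
\begin{equation}\label{val}
R(\eta)\neq0\quad\text{implies}\quad R(q)_p=R(\eta)_p.
\end{equation}

\begin{thm}\label{degree}
There is $P\in\cP(\bG)$ with $P(q)=\abs L/\theta(1)$ such that:
\\$\mathrm{(i)}$ $\mu$ divides $P$.
\\$\mathrm{(ii)}$ If $\eta$ is defined, $\mu(\eta)=0$, and $\eta$ is a simple root of $P$, then \eqref{goal} holds.
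\end{thm}

\begin{thm}\label{order}
Either $p^k\abs Z_p$ divides $\mu(q)$, or $\eta$ is defined, $p^k\abs Z_p$ divides $(q-\eta)\mu(q)$, and one of the following holds:
\\$\mathrm{(a)}$ $\mu(\eta)=0$.
\\$\mathrm{(b)}$ $L=\SL_n(\eta q)$ and $p^k\abs Z_p$ divides $(q^n-\eta^n)/(q-\eta)$.
\end{thm}

As usual, $\SL_n(-q)$ means $\mathrm{SU}_n(q)$.

\begin{proof}[Proof of Theorem \ref{main}]
The quotient $P/\mu$ has algebraic integer coefficients, so $\mu(q)$ divides $P(q)$. This gives \eqref{goal} in the first case of Theorem \ref{order}. In the second case, \eqref{goal} follows in the same way if $(X-\eta)\mu$ divides $P$, so suppose that it does not. If $\mu(\eta)=0$, then $\eta$ is a simple root of $P$, and Theorem \ref{degree}(ii) applies.

Otherwise $P(\eta)\neq0$ and (b) holds. By the hook formula, the polynomials for $\SL_n(\eta q)$ have the form
$$cX^a(X-\eta)^{-1}\prod_{i=1}^t(X^{h_i}-\eta^{h_i}),$$
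where $c$ is an integer, and $h_1=n$ if $t=1$. Since $P(\eta)\neq0$, we have $t=1$, and \eqref{goal} follows from (b). So \eqref{goal} holds in every case, contrary to $k>d$.
\end{proof}

\section{Extension of the ground field}\label{Field}

In this section we prove Theorem \ref{degree}. Let $\cF$ be the set of primes $f\equiv1\pmod{12r\abs Wo(\alpha)}$ which do not divide $\abs L$. It is infinite by Dirichlet's theorem. We shall repeatedly replace $\cF$ by an infinite subset. In particular we may take $f$ to be large, and we may assume that any object with finitely many possibilities is independent of $f$. For $f\in\cF$ we have $w_1^f=w_1$ and $y^f=y$, and $q^f\equiv q\pmod f$ in the ring of algebraic integers.

Put $L_f=\bG^{F^f}$. The group $\Gamma/\gen{F^f}$ acts on $L_f$. It is the direct product of $\gen F$, of order $f$, and the image of $\gen{F_1^f,y}$. We identify the second factor with $\gen\alpha$ by restriction to $L$. Then $x$ is a power of $\alpha$ as an automorphism of $L_f$. Form the semidirect product $G_f=L_f\gen\alpha$. The map $F$ acts on $G_f$ with fixed points $L\gen\alpha$, so $\abs{G_f}\equiv\abs{L\gen\alpha}\not\equiv0\pmod f$.

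Let $\bM$ be $\bG$ or a $\Gamma$-stable Levi subgroup. The Glauberman correspondence \cite[Theorems 13.1 and 13.14]{Isaacs} is a bijection $\psi\mapsto\psi_f$ from $\Irr(\bM^F\gen\alpha)$ to the set of $F$-invariant irreducible characters of $\bM^{F^f}\gen\alpha$. It satisfies
\begin{equation}\label{Glauberman}
\psi_f(h)\equiv\pm\psi(h)\pmod f\quad\text{for all }h\in\bM^F\gen\alpha.
\end{equation}

\begin{lem}\label{lift}
Suppose that $\psi(\alpha)\neq0$. After shrinking $\cF$, the value $\psi_f(\alpha)$ is not divisible by $f$, and there is $Q\in\cP(\bM)$ such that
$$\abs{\bM^F}/\psi(1)=Q(q)\quad\text{and}\quad\vert\bM^{F^f}\vert/\psi_f(1)=Q(q^f)\quad\text{for all }f\in\cF.$$
\end{lem}

\begin{proof}
The first claim holds for large $f$ by \eqref{Glauberman}. So $\psi_f$ is irreducible on $\bM^{F^f}$, and we may assume that the second equation holds with a fixed $Q$. Reducing it modulo $f$ gives $\abs{\bM^F}\equiv\pm Q(q)\psi(1)$. This holds for infinitely many $f$, and $Q(q)>0$, so the first equation follows.
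\end{proof}

Let $P$ be the polynomial given by Lemma \ref{lift} for $\chi$, and let $\theta_f$ be the restriction of $\chi_f$ to $L_f$.

For a $p$-element $u$, write $\Br_u$ for the Brauer homomorphism in characteristic $p$, which truncates an element of the group algebra to the centralizer of $u$. We use the theorem of Brou\'e and Michel \cite[Th\'eor\`emes 2.2 and 3.2]{BM}. For a semisimple $p'$-element $s$ of the dual of a finite reductive group, the union of the Lusztig series labelled by elements with $p'$-part $s$ is a union of $p$-blocks. Let $e_s$ be its idempotent. If $u$ is a $p$-element, then $\Br_u(e_s)$ is the sum of the idempotents $e_t$ of the connected centralizer of $u$ whose labels $t$ map to the class of $s$. In particular these $t$ have the same order as $s$.

\begin{lem}\label{translate}
Let $z\in\bT^{F_1^f}$ have order prime to $\abs{L\gen\alpha}$. Then $z\in L_f$, $z$ commutes with $\alpha$, and $\chi_f(\alpha z)=\chi_f(\alpha)\neq0$.
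\end{lem}

\begin{proof}
The first two claims hold because $F_1^f$ and $y$ fix $z$. Let $s$ label the Lusztig series of $\theta_f$. Since $\theta_f$ is $F$-invariant, the geometric class of $s$ in the dual group is $F$-stable. By Lang's theorem it contains an $F$-fixed element, so $o(s)$ divides $\abs L$.

Let $b$ be the $p$-block idempotent of $\theta_f$. By the theorem of Brou\'e and Michel, $\Br_{\tilde x}(b)$ is a sum of blocks of $\bH^{F^f}$ whose characters lie in series labelled by elements of order prime to $o(z)$. The central element $z$ of $\bH^{F^f}$ is in the kernel of these characters. Hence $z\,\Br_{\tilde x}(b)=\Br_{\tilde x}(b)$.

As $x$ is a power of $\alpha_p$, we have $z\in C_{L_f}(\alpha_p)\leq\bH^{F^f}$. Also $b$ is central in the group algebra of $G_f$. Truncating further, we obtain
$$z\,\Br_{\alpha_p}(b)=\Br_{\alpha_p}(b).$$
Every block of $C_{G_f}(\alpha_p)$ which induces the block of $\chi_f$ is a summand of $\Br_{\alpha_p}(b)$. So $z$ acts trivially on its simple modules, and its Brauer characters take the same value at $\alpha_{p'}z$ as at $\alpha_{p'}$. The result follows from Brauer's second main theorem.
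\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}$\mathrm{(i)}$]
Let $\zeta$ be an eigenvalue of $w$, and write $\zeta=\zeta_1^m$ with $\zeta_1$ an eigenvalue of $w_1$. Then $\beta=q_1\zeta_1$ is an eigenvalue of $F_1$ on $Y(\bT)$. It is an algebraic integer, and all its conjugates have absolute value $q_1>1$. Fix a number field containing the eigenvalues of $F_1$ and $w_1$ and the coefficients of $P$.

For large $f$, the number $(\beta^f-1)/(\beta-1)$ is not a unit. Let $\mathfrak l$ be a prime ideal dividing it, lying over the rational prime $\ell$. If $\beta\equiv1\pmod{\mathfrak l}$, then $\ell=f$ divides the norm of $\beta-1$, which is impossible for large $f$. So $\beta$ has order $f$ modulo $\mathfrak l$. It follows that $\ell\to\infty$ as $f\to\infty$. Moreover
\begin{equation}\label{root}
q^f\zeta=\beta^{mf}\equiv1\pmod{\mathfrak l}.
\end{equation}

Now $\ell$ divides $\abs{\det(F_1^f-1)}=\vert\bT^{F_1^f}\vert$, so there is $z\in\bT^{F_1^f}$ of order $\ell$. For large $f$, Lemma \ref{translate} gives $\chi_f(\alpha z)\neq0$. By the Brauer--Nesbitt theorem, $\ell$ divides $\abs{G_f}/\chi_f(1)=o(\alpha)P(q^f)$. Hence $P(\zeta^{-1})\in\mathfrak l$ by \eqref{root}. This holds for infinitely many $\mathfrak l$, so $P(\zeta^{-1})=0$. As $\mu$ has no repeated roots, it divides $P$.
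\end{proof}

For the second part we use a result of Isaacs and Navarro \cite[Theorem 2.1]{IN}. Let $\xi\in\Irr(G)$ lie in an $\ell$-block with cyclic defect group $D$. Then there is an irreducible character $\xi'$ in the Brauer correspondent block of $N_G(D)$ such that
\begin{equation}\label{INcong}
\big(\abs G/\xi(1)\big)_{\ell'}\equiv\pm\big(\abs{N_G(D)}/\xi'(1)\big)_{\ell'}\pmod\ell.
\end{equation}

\begin{proof}[Proof of Theorem \ref{degree}$\mathrm{(ii)}$]
Take $\ell$ and $z$ as in the proof of (i), with $\zeta=\eta$. Then $q^f\equiv\eta\pmod\ell$; put $\ell^a=(q^f-\eta)_\ell$. Write $P=(X-\eta)P_0$, so that $P_0(\eta)$ is a nonzero integer. For large $f$ we have $P(q^f)_\ell=\ell^a$, and the Sylow $\ell$-subgroups of $G_f$ are abelian. So the $\ell$-block $B$ of $\chi_f$ has defect groups of order $\ell^a$.

\emph{Step 1: the defect group.} Let $\bM=C_\bG(z)$. It contains a fixed maximal torus of $\bH$, so we may assume that it is independent of $f$. For large $\ell$ we have $z\in Z(\bM)^\circ$, and $\bM$ is a proper Levi subgroup. Since $F^f$ fixes $z$, we have $w(z)=z^\eta$, and so $F(z)=z^{\eta q}$. Thus $\bM$ is stable under $\gen{F,F_1^f,y}=\Gamma$. Put $C=C_{G_f}(z)=\bM^{F^f}\gen\alpha$, and let $D$ be the Sylow $\ell$-subgroup of $(Z(\bM)^\circ)^{F^f}$. Then $z\in D\trianglelefteq C$.

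On the cocharacters of $Z(\bM)^\circ$, write $F=qw_\bM$. Then $\ell$ divides $\det(q^fw_\bM-1)$, which is congruent to $\det(\eta w_\bM-1)$ modulo $\ell$. As $\ell$ is large, $\eta$ is an eigenvalue of $w_\bM$. So $D$ contains a cyclic group of order $\ell^a$. Since $\chi_f(\alpha z)\neq0$, some block $b$ of $C$ induces $B$. A defect group of any such $b$ contains $D$ and lies in a defect group of $B$. Hence $D$ is cyclic of order $\ell^a$, and is a defect group of both $b$ and $B$.

The $\ell'$-element $\alpha$ centralizes $z$, and therefore $D$. So $C=C_{G_f}(D)$. Since $N_{L_f}(D)$ normalizes $\bM$, we have $\abs{N_{G_f}(D):C}\leq\abs W$.

\emph{Step 2: descent to $\bM^F$.} The blocks $b$ of $C$ inducing $B$ form one orbit under $N_{G_f}(D)$, and they have central defect group. So each has a unique irreducible Brauer character, which is the restriction of its canonical character $\varphi^b$, and all characters in $\Irr(b)$ have the same degree \cite[Theorems 9.7 and 9.12]{Navarro}. Lemma \ref{translate} and the second main theorem give
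$$\chi_f(\alpha)=\chi_f(\alpha z)=\sum_bd_b\,\varphi^b(\alpha)$$
with algebraic integers $d_b$. The map $F$ permutes the blocks $b$, of which there are at most $\abs W<f$, so it fixes each $\varphi^b$. As $f$ does not divide $\chi_f(\alpha)$, it fails to divide some $\varphi^b(\alpha)$. By \eqref{Glauberman}, this $\varphi^b$ is $\varphi_f$ for some $\varphi\in\Irr(\bM^F\gen\alpha)$ with $\varphi(\alpha)\neq0$. We may assume that $\varphi$ is independent of $f$. Let $Q$ be its polynomial from Lemma \ref{lift}.

Let $A$ be the centralizer of $L$ in $L\gen\alpha$. It is an abelian normal subgroup of order $\abs Z\abs{\gen\alpha\cap S}$, and it meets $\gen\alpha$ trivially. An element of $L$ which induces a power of $\alpha$ on $L$ induces a power of $y$ on $\bG$, so it centralizes $\bT$ and lies in $\bM$. Hence $A\leq\bM^F\gen\alpha$, and $\abs{\bM^F\gen\alpha:A}<\abs{S\gen\alpha}$. By the minimality of our counterexample, $o(\alpha)$ divides $\abs{\bM^F\gen\alpha:A}/\varphi(1)$. In other words, $\abs A$ divides $\abs{\bM^F}/\varphi(1)$, and so
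\begin{equation}\label{ind}
p^k\abs Z_p\quad\text{divides}\quad Q(q).
\end{equation}

\emph{Step 3: comparison of $P$ and $Q$.} We have $Q(q^f)_\ell=\abs D=\ell^a$. As $\ell$ is large, $Q=(X-\eta)Q_0$ for some $Q_0\in\mathbb Z[X]$. Apply \eqref{INcong} to $\xi=\chi_f$. The character $\xi'$ lies over a character of degree $\varphi_f(1)$ of $C$. So
$$\abs{N_{G_f}(D)}/\xi'(1)=E\abs C/\varphi_f(1),$$
where $E$ is an integer dividing $\abs{N_{G_f}(D):C}$. After cancelling $o(\alpha)(q^f-\eta)_{\ell'}$, the congruence becomes
$$P_0(\eta)\equiv\pm EQ_0(\eta)\pmod\ell.$$
Since $E\leq\abs W$, this is an equality for large $\ell$. Thus $Q_0(\eta)$ is a nonzero divisor of $P_0(\eta)$. By \eqref{val}, $Q(q)_p$ divides $P(q)_p$, and \eqref{goal} follows from \eqref{ind}.
\end{proof}

\section{Orders of semisimple elements}\label{Orders}

It remains to prove Theorem \ref{order}. No characters are involved, and we use only that $x\in\gen y\cap S$ has order $p^k$ with $k\geq3$ (Lemma \ref{small}).

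Let $\bar\bH$ and $\bar\bT$ be the images of $\bH$ and $\bT$ in $\bG_{\rm ad}$. Thus $\bar\bH$ is the connected centralizer of $x$. We first note that
\begin{equation}\label{inner}
\text{every inner element $y'$ of $\gen y$ with $x\in\gen{y'}$ lies in $\bar\bH$.}
\end{equation}
Indeed, a maximal torus containing the semisimple part of $y'$ contains $x$, and the component group of the centralizer of $x$ has order prime to $r$. In particular, if $y$ is inner, then $\bT=Z(\bH)^\circ$.

The next three lemmas cover all cases.

\begin{lem}
Theorem \ref{order} holds if $L=\SL_n(\varepsilon q)$ and $y$ is inner.
\end{lem}

\begin{proof}
Put $v=\varepsilon q$. The map $\lambda\mapsto\lambda^v$ induces a permutation $\sigma$ of the distinct eigenvalues of $\tilde x$. The space $Y(\bT)\otimes\mathbb Q$ is the corresponding permutation module with one trivial summand removed, and $w$ acts as $\varepsilon\sigma$. Let $\lambda$ be an eigenvalue of largest order, and let $h$ be the length of its orbit. Then $o(\tilde x)$ divides $v^h-1$, and $\mu$ is divisible by $((\varepsilon X)^h-1)/(\varepsilon X-1)$. Also $\abs Z=(n,v-1)$. If $p\nmid v-1$, it follows that $p^k\abs Z_p$ divides $\mu(q)$.

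Suppose that $p=2$ and $v\equiv3\pmod4$, so that $\eta=-\varepsilon$. Then $h$ is even because $o(\lambda)>2$, so $\mu(\eta)=0$. Here $2^k$ divides $2\mu(q)$ and $\abs Z_2\leq2$. As $4$ divides $q-\eta$, we are in case (a).

In the remaining case $\eta=\varepsilon$, and $\abs Z$ divides $q-\eta$. If $\sigma$ has more than one orbit, then $(\varepsilon X)^h-1$ divides $\mu$, and we are in case (a). If it has one orbit, then $x$ has order $o(\lambda^{v-1})=h$. This power of $p$ divides $(v^h-1)/(v-1)$, and hence $\mu(q)$. Moreover $\bH^F$ contains a Coxeter torus of $L$, of order $(q^n-\eta^n)/(q-\eta)$. This torus contains $\gen{\tilde x,Z}$, which has order $p^k\abs Z$. So we are in case (b).
\end{proof}

\begin{lem}
Theorem \ref{order} holds if $\bG$ has type $A$ and $y$ is outer. It also holds if $\bG$ has type $B$, $C$ or $D$ and neither $F$ nor $y$ involves triality.
\end{lem}

\begin{proof}
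Both $F$ and $y$ act on the natural quotient $\bG'=\SL(V)$, $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$ of $\bG$. (In type $D_4$ their graph parts commute, so a suitable $V$ exists.) We claim that $x$ lifts to a $p$-element $x'\in\bG'$ fixed by $F$ and $y$.

In types $B$, $C$ and $D$, the automorphism $y$ is induced by an isometry $\tilde y$ of $V$. The image of $\tilde x$ is a power of $\tilde y$ up to sign, and will serve as $x'$. In type $A$, let $\tilde y$ induce $y$ in the extension of $\SL(V)$ by the standard graph automorphism. Then $F(\tilde y)=c\tilde y$ for a scalar $c$. As $\tilde y$ inverts scalars, $F$ fixes $\tilde y^2$. Since $x\in\gen{y^2}$, we can choose $x'\in\gen{\tilde y^2}$.

The eigenvalues of $x'$, with their multiplicities, are invariant under inversion. For an eigenvalue $\kappa\neq\pm1$, let $\xi_\kappa(t)$ act as $t$ on the $\kappa$-eigenspace, as $t^{-1}$ on the $\kappa^{-1}$-eigenspace, and trivially on the other eigenspaces. The cocharacter $\xi_\kappa$ is central in $C_{\bG'}(x')^\circ$ and is fixed by $y$, so $\xi_\kappa\in Y(\bT)\otimes\mathbb Q$. These vectors are linearly independent apart from the relations $\xi_{\kappa^{-1}}=-\xi_\kappa$, and $w\xi_\kappa=\xi_{\kappa^q}$.

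Let $\lambda$ be an eigenvalue of largest order, so that $p^k$ divides $o(\lambda)$. Let $h\geq1$ be minimal with $\lambda^{q^h}=\lambda^\delta$ for some sign $\delta$. Then $X^h-\delta$ divides $\mu$, and $p^k$ divides $q^h-\delta$. This finishes the proof if $p\nmid\abs Z$. Otherwise either $p=2$, or $L=\SL_n(\varepsilon q)$ with $p\mid q-\varepsilon$. In both cases $\eta$ is defined and $\abs Z_p$ divides $q-\eta$. Finally $q^h\equiv\delta\pmod{p^k}$ gives $\eta^h=\delta$, so $\mu(\eta)=0$.
\end{proof}

\begin{lem}
Theorem \ref{order} holds if $\bG$ has exceptional type. It also holds if $\bG$ has type $D_4$ and $F$ or $y$ involves triality.
\end{lem}

\begin{proof}
Let $i$ be the order of $x$ modulo $\bar\bT$, and $i_0$ its order modulo $Z(\bar\bH)^\circ$. Since $x^i\in\bar\bT^F$,
\begin{equation}\label{loss}
p^k\quad\text{divides}\quad i\,\mu(q).
\end{equation}
Up to conjugacy, the root system of $\bH$ has a base obtained by deleting a nonempty set $J$ of nodes from the extended Dynkin diagram \cite[\S2.15]{Humphreys}. Label the nodes by the coefficients of the highest root, the extra node having label $1$. Then $\dim Z(\bH)=\abs J-1$, and $i_0$ divides every label in $J$. The labels are at most $6$ and $p^k\geq8$, so $\abs J\geq2$. This leaves the following possibilities.
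$$\begin{array}{l|l|l}
\text{type}&\text{labels}&\text{possible }i_0>1\\ \hline
G_2&1,2,3&\text{none}\\
D_4&1,1,1,1,2&\text{none}\\
F_4&1,2,2,3,4&2,\text{ with }\dim Z(\bH)\leq2\\
E_6&1,1,1,2,2,2,3&2,\text{ with }\dim Z(\bH)\leq2\\
E_7&1,1,2,2,2,3,3,4&2,\ 3\\
E_8&1,2,2,3,3,4,4,5,6&2,\ 3,\ 4
\end{array}$$

If $y$ is inner, then $i=i_0$. Otherwise let $t$ be the order of $y$ modulo inner automorphisms. Then $t=2$ in type $E_6$, and $t=3$ in type $D_4$ because $y$ commutes with $F$. By \eqref{inner}, $y^t$ acts trivially on $Z(\bar\bH)$. The norm map $u\mapsto u\,y(u)\cdots y^{t-1}(u)$ sends $Z(\bar\bH)^\circ$ into $\bar\bT$, and sends $x^{i_0}$ to $x^{ti_0}$. So $i$ divides $ti_0$.

Now $\abs Z$ divides $4$, $3$ and $2$ in types $D_4$, $E_6$ and $E_7$ respectively, and is $1$ in the other types. So in every case $i\abs Z_p$ divides $3$ or $4$. If $i\abs Z_p=1$, as happens in types $G_2$ and ${}^2F_4$, we are done by \eqref{loss}. Otherwise $p\leq3$, the sign $\eta$ is defined, and $i\abs Z_p$ divides $q-\eta$. It remains to prove that $\mu(\eta)=0$.

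Suppose not. Then $\mu(q)_p=p^c$, where $c$ is the number of nontrivial powers of $p$ occurring as orders of eigenvalues of $\eta w$. Counting eigenvalues gives $p^c\leq\dim\bT+1$. We show that $k\leq2$, which is a contradiction.

\emph{The case $p=3$.} Here $i\leq3$ and $c\leq2$. If $c=2$, then $\bT$ is a maximal torus of $E_8$, and $i=1$. So $k\leq2$ by \eqref{loss}.

\emph{The case $p=2$, in types $D_4$, $F_4$ and $E_6$.} We claim that either $i=1$, or $i=2$ and $\dim\bT\leq2$. Since $\dim\bT\leq6$, this gives $k\leq2$ by \eqref{loss}. The claim follows from what we have shown, except in type $E_6$ with $y$ outer.

In that case $y$ acts on $Z(\bar\bH)$ as its $2$-part $y_2$ does, and $y_2$ is a semisimple automorphism. So after conjugation $y_2=u\gamma$, where $\gamma$ is the standard graph automorphism attached to a maximal torus $\bT_0$ of $\bG_{\rm ad}$, and $u\in\bT_0^\gamma$ (see \cite[\S\S7, 8]{Steinberg}). The group $\bT_0^\gamma$ is a maximal torus of $\bG_{\rm ad}^\gamma$, which has type $F_4$, and the restrictions of the roots of $E_6$ to it are exactly the roots of $F_4$. Now $x\in\gen{u^2}\leq\bT_0^\gamma$. Hence $Z(\bar\bH)^y=Z(\bar\bH)\cap\bT_0^\gamma$ is the centre of the centralizer of $x$ in $F_4$. The claim follows from the row for $F_4$ in the table.

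\emph{The case $p=2$, in types $E_7$ and $E_8$.} Here $\bT=Z(\bH)^\circ$. On the $F$-stable maximal tori of $\bH$, the map $F$ acts as $qw'$, where $w'$ runs over a coset of the Weyl group of $\bH$. That Weyl group has no nonzero invariants in the positive exterior powers of the span of its roots. So the determinant of $1-\eta w'$ on this span has average $1$ over the coset. Since also $\mu(\eta)\neq0$, we can choose such a torus $\bT'$ for which $w''=\eta w'$ has no eigenvalue $1$. Note that $w''\in W$, because $-1\in W$, and that $F=(\eta q)w''$ on $\bT'$.

Let $U$ be the Sylow $2$-subgroup of the finite group of fixed points of $w''$ on $\bT'$. By \eqref{val},
$$\abs U=\abs{\det(w''-1)}_2=\abs{\det(\eta qw''-1)}_2=\vert\bT'^F\vert_2.$$
If $u\in U$, then $C_\bG(u)$ is connected, so $w''$ lies in its Weyl group and acts trivially on its centre. Therefore $C_\bG(u)$ is semisimple, and the order of $u$ modulo $Z(\bG)$ divides the label of the single deleted node. This gives $u^4=1$, except possibly in type $E_7$ when the label is $4$. In that case $C_\bG(u)$ has type $A_3A_3A_1$, its centre has exponent dividing $4$, and again $u^4=1$.

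Since $\eta q\equiv1\pmod4$, it follows that $F$ fixes $U$ pointwise. So $U$ is the Sylow $2$-subgroup of $\bT'^F$. It therefore contains $\tilde x$, and $k\leq2$.
\end{proof}

This proves Theorem \ref{order}, and completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, Generic blocks of finite reductive groups, \emph{Ast\'erisque} 212 (1993), 7--92.

\bibitem{BM} M. Brou\'e and J. Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, \emph{J. reine angew. Math.} 395 (1989), 56--67.

\bibitem{GM} M. Geck and G. Malle, \emph{The Character Theory of Finite Groups of Lie Type: A Guided Tour}, Cambridge University Press, 2020.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, American Mathematical Society, 1998.

\bibitem{HT} B. Hartley and A. Turull, On characters of coprime operator groups and the Glauberman character correspondence, \emph{J. reine angew. Math.} 451 (1994), 175--219.

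\bibitem{Humphreys} J. E. Humphreys, \emph{Conjugacy Classes in Semisimple Algebraic Groups}, American Mathematical Society, 1995.

\bibitem{Isaacs} I. M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, 1976.

\bibitem{IN} I. M. Isaacs and G. Navarro, New refinements of the McKay conjecture for arbitrary finite groups, \emph{Ann. of Math.} 156 (2002), 333--344.

\bibitem{KM} R. Kessar and G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, \emph{Ann. of Math.} 178 (2013), 321--384.

\bibitem{MNT} G. Malle, G. Navarro and P. H. Tiep, Zeros of characters and orders of elements in finite groups, arXiv:2605.04513 (2026).

\bibitem{Navarro} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge University Press, 1998.

\bibitem{Steinberg} R. Steinberg, \emph{Endomorphisms of Linear Algebraic Groups}, Mem. Amer. Math. Soc. 80, 1968.

\bibitem{Wilde} T. Wilde, Orders of elements and zeros and heights of characters in a finite group, arXiv:math/0604337 (2006).

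\end{thebibliography}

\end{document}
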